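\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb K}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\bL}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\m}{\mathfrak m}
\newcommand{\M}{\mathcal M^{\hat\mu}}
\newcommand{\oM}{\overline{\mathcal M}{}^{\hat\mu}}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\red}{\mathrm{red}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
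\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{On motivic vanishing cycles of almost closed 1-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A 1-form $\om$ on a smooth variety $U$ in characteristic zero is \emph{almost closed} if $d\om$ vanishes on the zero scheme $X$ of $\om$. Such schemes are the local models for symmetric obstruction theories, and they need not be critical loci. We attach motivic vanishing cycles to them, in three steps.
\smallskip

\noindent{\bf(a)} After a finite sequence of weighted and toric blow-ups, $\om$ becomes a monomial times a nowhere vanishing logarithmic form.
\smallskip

\noindent{\bf(b)} Integrating $\om$ along arcs gives a rational motivic zeta function. Its limit defines a motive $MF_{U,\om}\in\M_X$, which is the motivic vanishing cycle of $f$ when $\om=df$, and whose Euler characteristic is the Behrend function.
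\smallskip

\noindent{\bf(c)} Every scheme $X$ with a symmetric obstruction theory has a natural motive in $\M_X$ lifting its Behrend function. For proper $X$ this motive depends only on the scheme. Given an orientation, the gluing theorem of Bussi, Joyce and Meinhardt holds with no d-critical structure.
\smallskip

In particular, each Donaldson--Thomas type invariant of a projective scheme is the Euler characteristic of a canonical monodromic motive.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Bussi, Joyce and Meinhardt \cite[Th.~5.10]{BJM} glued the motivic vanishing cycles $MF^{\rm mot,\phi}_{U,f}$ of Denef--Loeser \cite{DL3} and Looijenga \cite{Looi} to a motive $MF_{X,s}$ on any oriented d-critical locus $(X,s)$ in the sense of Joyce \cite{Joyc}. It lies in a quotient $\oM_X$ of the monodromic Grothendieck ring $\M_X$. Their theorem has since been extended to Artin stacks by Ben-Bassat, Brav, Bussi and Joyce \cite{BBBJ} and Bu \cite{Bu}, and to non-archimedean spaces by Jiang \cite{Jian}. All of these constructions start from local potentials $f$.

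The numerical theory needs no potentials. Behrend \cite{Behr} proved that the virtual count of a projective scheme $X$ with a symmetric obstruction theory is a weighted Euler characteristic $\chi(X,\nu_X)$, and so depends only on $X$. Such an $X$ is locally the zero scheme of an almost closed 1-form. Pandharipande and Thomas \cite{PaTh} showed that it can fail to be a critical locus, even locally. This paper removes the potentials from the motivic theory.

Let $\om$ be an almost closed 1-form on a smooth variety $U$, with zero scheme $X$. Our main results are Theorems \ref{resthm}, \ref{zetathm} and \ref{mainthm}. The first resolves the singularities of $\om$, in every dimension. We can write $d\om=\om\circ\theta$ for a vector-valued 2-form $\theta$. The key point, Proposition \ref{key}, is that $\theta$ acquires no poles under the weighted blow-ups which the form itself dictates. So almost closedness survives each step, and it supplies the hypersurfaces of maximal contact for the next.

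Although $\om$ has no primitive on $U$, it has one along every arc. This defines a motivic zeta function. Our second result, Theorem \ref{zetathm}, says that this series is rational. Its normalized limit $MF_{U,\om}$ equals $MF^{\rm mot,\phi}_{U,f}$ when $\om=df$, satisfies a Thom--Sebastiani formula, and has Euler characteristic $\nu_X$.

Our third result, Theorem \ref{mainthm}, concerns \emph{symmetric structures} $\ka$ on a scheme $X$. Both symmetric obstruction theories and d-critical structures induce them. We construct a motive $MF_{X,\ka}$ in the ring $\M_X$ itself, without an orientation. Twisting it by an orientation gives a motive which satisfies the gluing formula of \cite[Th.~5.10]{BJM} in $\oM_X$, and which lifts $MF_{X,s}$ in the d-critical case. If $X$ is proper then $MF_{X,\ka}$ is independent of $\ka$. This lifts Behrend's theorem to motives.

The hypotheses cannot simply be dropped. The zeta function of an arbitrary 1-form can be irrational (Example \ref{irrat}), and on a non-proper scheme the motive can depend on $\ka$ (Example \ref{nonproper}).

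Several of our tools come from earlier work. The invariant in \S\ref{sres} is modelled on that of Abramovich--Temkin--W\l odarczyk \cite{ATW} and McQuillan \cite{McQu} for ideals; see Brais \cite{Brai} for a treatment by Newton polyhedra. We handle its monomial part in the manner of Quek \cite{Quek}, and present blow-ups by torus actions as in W\l odarczyk \cite{Wlod}. The computation in \S\ref{szeta} follows Denef and Loeser, with twisted arcs as in Yasuda \cite{Yasu}. In \S\ref{sdep} we use the path method of Moser and Mather \cite{Math}. The separation of a motive into a minimal part and a quadratic part is due to Kontsevich and Soibelman \cite{KoSo}.

Section \ref{sback} collects background. Sections \ref{sres} and \ref{szeta} prove the first two theorems, \S\ref{sdep} compares forms with the same zero scheme, and \S\ref{smain} proves the third theorem and extends the construction to stacks.
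\medskip

\noindent{\bf Conventions.} We fix an algebraically closed field $\K$ of characteristic zero, and $k$ denotes a field containing $\K$. Schemes are of finite type, over $\K$ unless another field is named. Points need not be closed. We regard $x\in X$ as a rational point of $X_{k(x)}$, so that $T_xX$ is the dual of $\Omega_X\otimes k(x)$.

\section{Background material}\label{sback}

\subsection{Rings of motives}

We use the notation of \cite[\S2]{BJM}. Thus $\M_X$ is the Grothendieck group of $X$-schemes with a good action of $\hat\mu=\varprojlim\mu_m$, with $\bL=[\A^1]$ inverted. Products of motives are always taken with the convolution $\odot$, and we often omit the symbol. The element $\bL^{1/2}=1-[\mu_2]$ has square $\bL$. The Euler characteristic is a ring morphism $\chi:\M_\K\to\Z$ with $\chi(\bL^{1/2})=-1$.

A principal $\Z_2$-bundle $P$ has a motive $\Upsilon(P)=\bL^{-1/2}(1-[P])$. The ring $\oM_X$ is the quotient of $\M_X$ by the ideal generated by all pushforwards of elements $\Upsilon(P\otimes Q)-\Upsilon(P)\Upsilon(Q)$. In both rings, motives can be defined and compared stratum by stratum.

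Suppose $\Gm$ acts on an $X$-scheme $Y$, and $h:Y\to\A^1$ is homogeneous of weight $m>0$. Put
\[
[Y,h]=[h^{-1}(0)]-[h^{-1}(1)]\in\M_X,
\]
where $\hat\mu$ acts trivially on the first term and through $\mu_m$ on the second. We use the following standard facts; compare \cite{GLM,Looi}.
\begin{itemize}
\item[(M1)] An element of $\M_X$ is zero if its fibre in $\M_{k(x)}$ is zero for every $x\in X$.
\item[(M2)] $[Y\times_XY',h+h']=[Y,h]\odot[Y',h']$ for $h,h'$ of the same weight.
\item[(M3)] Let $Y'\to Y$ be an equivariant piecewise affine bundle of rank $e$. Then $[Y',h']=\bL^e[Y,h]$ if $h'$ is the pullback of $h$. If $h'$ is affine and nonconstant on every fibre, then $[Y',h']=0$.
\item[(M4)] If a split torus acts on $Y$ and $h$ is semi-invariant, then $[Y,h]$ is the same for all one-parameter subgroups giving $h$ positive weight.
\end{itemize}
Here (M1) follows by spreading out, and (M2) restates the definition of $\odot$. The others hold because linear $\hat\mu$-actions on affine spaces are ignored in $\M_X$, and a variety with a torus action is piecewise the product of an orbit with a variety on which the action is trivial.

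\subsection{Recurrent sequences}\label{srec}

Call a sequence $(c_m)_{m\ge1}$ in $\M_X$ \emph{recurrent} if $\sum_{m\ge1}c_mT^m=P(T)/Q(T)$, where $Q$ is a product of factors $1-\bL^aT^b$ with $a\in\Z$, $b\ge1$, and $P$ is a polynomial with $\deg P\le\deg Q$. The linear recurrence given by $Q$ then extends the sequence uniquely to all $m\in\Z$, and
\[
c_0=-\lim_{T\to\infty}\sum_{m\ge1}c_mT^m.
\]
Termwise sums and products of recurrent sequences are recurrent, and $(c_m)\mapsto c_0$ respects both operations \cite[\S5.1]{DL2}, \cite[\S7]{Looi}.

\subsection{Almost closed 1-forms}

Let $U$ be smooth of dimension $n$, and $\om$ a 1-form on $U$ with zero scheme $X$ and ideal $I_X=\om(TU)$. It is \emph{almost closed} if $d\om\in I_X\Omega^2_U$. For affine $U$ this means that
\[
d\om=\om\circ\theta\quad\text{for some }\theta\in H^0(\Omega^2_U\otimes TU).
\]
The derivative of $\om$ along $X$ is then a symmetric map $TU|_X\to T^*U|_X$, which we call the \emph{Hessian}. This two-term complex maps to the truncated cotangent complex $[I_X/I_X^2\to T^*U|_X]$ by $(\om,\mathrm{id})$, and so gives a symmetric obstruction theory on $X$ in the sense of \cite{BeFa}. We need the following results from \cite[Prop.~3.14, Th.~4.18, Prop.~4.22 and its proof]{Behr}.

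\begin{thm}[Behrend]\label{behrend}
{\bf(i)} Every symmetric obstruction theory on a scheme is Zariski locally isomorphic to that of an almost closed $1$-form.

{\bf(ii)} If $X$ is projective over $\C$ with a symmetric obstruction theory, then $\deg[X]^{\rm vir}=\chi(X,\nu_X)$.

{\bf(iii)} Let $\K=\C$ and let $\om$ be almost closed. Take coordinates $z_j$ centred at a closed point $x\in X$, and put $\rho=\sum|z_j|^2$. The normal cone $C_{X/U}\subset T^*U$, which is the limit of the graphs of $\lambda\om$ as $\lambda\to\infty$, has an isolated intersection with the graph of $\partial\rho$ at $(x,0)$. The intersection number is $\nu_X(x)$, when the graph is oriented by $U$.
\end{thm}

By (iii), for $\epsilon$ small and then $\lambda$ large, $\nu_X(x)$ is the degree of $\lambda\om-\partial\rho$ as a map from the sphere $\{\rho=\epsilon^2\}$ to $\C^n\setminus\{0\}$.

\section{Resolving almost closed 1-forms}\label{sres}

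In this section $U$ is smooth, connected and affine of dimension $n$ over $k$, and $\om\ne0$ is almost closed, with zero scheme $X$.

\begin{dfn}\label{model}
A \emph{model} is a smooth variety $B$ with an action of $G=\Gm^r$, an invariant morphism $\pi:B\to U$, and a smooth equivariant morphism $s=(s_1,\ldots,s_r):B\to\A^r$ of relative dimension $n$, obtained from $B=U$, $r=0$ by finitely many operations of two kinds.

{\bf(W)} \emph{Weighted blow-up.} Let $C\subset\pi^{-1}(X)$ be smooth, closed and invariant. Let $\mathcal F^\bullet$ be an invariant filtration of $\cO_B$ by ideals, trivial off $C$. Suppose that near each point of $C$ it is defined by giving fixed weights $e_i,v_j\in\N$ to the $s_i$ and to relative coordinates $z_j$, where those of positive weight cut out $C$. On $\Spec_B\bigoplus_{c\in\Z}\mathcal F^c\sigma^{-c}$ we have local coordinates $\sigma,s_i',z_j'$ with
\[
s_i=\sigma^{e_i}s_i',\qquad z_j=\sigma^{v_j}z'_j.
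\]
Obtain $B'$ by removing the locus where all primed coordinates of positive weight vanish, and put $s'=(s_1',\ldots,s'_r,\sigma)$.

{\bf(T)} \emph{Toric modification.} Take a smooth fan with $r'$ rays subdividing $\R_{\ge0}^r$. Let $S'\subseteq\A^{r'}$ be the open set in its Cox presentation, and put $B'=B\times_{\A^r}S'$.

On a model, \emph{forms, vector fields and $d$ are relative to $s$}, unless we say otherwise. The exception is that $\xi_1,\ldots,\xi_r$ denote the vector fields generating the action of $G$. For $I\subseteq\{1,\ldots,r\}$, write $B_I$ for the fibre of $s$ where $s_i=0$ for $i\in I$ and $s_i=1$ otherwise.
\end{dfn}

On quotient stacks, (W) is a stack-theoretic weighted blow-up and (T) is a toroidal modification. By induction, every model has these properties.
\begin{itemize}
\item[(P1)] $V=[B/G]$ is a smooth Deligne--Mumford stack, proper over $U$ and isomorphic to it over $U\setminus X$. The divisors $E_i=[\{s_i=0\}/G]$ have simple normal crossings and map into $X$.
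\item[(P2)] The relative Jacobian of $\pi$ is a unit times a monomial $s^\ell$, with $\ell\in\N^r$.
\item[(P3)] Let $\ga(\tau)$ be an arc in $U$ not contained in $X$. There is a unique $a\in\Q_{\ge0}^r$, the \emph{type} of $\ga$, such that $\ga$ lifts to a Puiseux arc $\tilde\ga$ in $B$ with $s(\tilde\ga)=\tau^a$. The lift is unique.
\end{itemize}

\begin{thm}\label{resthm}
For each $x\in X(k)$ there are a model $B$ and $M,N\in\N^r$ such that:
\begin{itemize}
\item[{\bf(i)}] $\pi^*\om=s^N\eta$, where $\eta$ vanishes nowhere, and $N_i>0$ if $E_i\neq\emptyset$.
\item[{\bf(ii)}] $\m_x\cO_B=(s^M)$, and $d\eta$ is divisible by $s^M$.
\item[{\bf(iii)}] Call $I$ \emph{relevant} if $B_I\ne\emptyset$ and $M_i>0$ for some $i\in I$. For such $I$ there is a function $f_I$ on $B_I$ with $\eta|_{B_I}=df_I$ and $\eta(\xi_i)=-N_if_I$ for all $i\in I$.
\end{itemize}
\end{thm}

We prove this over $\bar k$. The centres will be Galois invariant, so the model descends to $k$. For the rest of \S\ref{sres}, points are $\bar k$-points.

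\subsection{Contact sequences}

Let $B$ be a model, and $\eta$ a 1-form on it such that $d\eta=\eta\circ\theta$ for some regular $\theta$. A \emph{weighting} at $b\in B$ gives real weights $e_i\ge0$ to the functions $u_i=s_i-s_i(b)$, and weights $v_1\ge\cdots\ge v_n\ge0$ to formal relative coordinates $z_j$ centred at $b$. We call $v$ its \emph{type}. The form $dz_j$ has weight $v_j$ and $\partial/\partial z_j$ has weight $-v_j$. A tensor has weight $\ge c$ if all its monomials do. These filtrations do not change if $z_j$ is replaced by another coordinate of weight $\ge v_j$. Setting $u=0$ gives weightings \emph{on the fibre}, to which everything below also applies. Types are ordered lexicographically.

\begin{dfn}
Let $\frac12\ge w_1\ge\cdots\ge w_p>0$, with $p\ge0$. Let $x_1,\ldots,x_p$ be functions with independent differentials on an open subset of $B$. A vector field \emph{of level $j$} is one which kills $x_1,\ldots,x_{j-1}$. We call $x_1,\ldots,x_p$ a \emph{contact sequence of type $w$} if each $x_i$ can be written as
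\begin{equation}\label{contact}
x_i=D_1\cdots D_{l-1}\bigl(\eta(D_l)\bigr),
\end{equation}
where $D_1,\ldots,D_l$ have levels $j_1,\ldots,j_l\le i$ and $w_{j_1}+\cdots+w_{j_l}=1-w_i$.
\end{dfn}

\begin{lem}\label{rigid}
Let $x_1,\ldots,x_p$ be a contact sequence of type $w$ near $b$. Suppose $\eta$ has weight $\ge1$ for a weighting at $b$ with $(v_1,\ldots,v_p)\le(w_1,\ldots,w_p)$. Then equality holds, the $x_i$ vanish at $b$, and they may be used as the first $p$ coordinates of the weighting.
\end{lem}

\begin{proof}
Suppose $v_j=w_j$ and $z_j=x_j$ for $j<i$, so that $v_i\le w_i$. A vector field of level $j\le i$ has weight $\ge-v_j\ge-w_j$. So $x_i$ has weight $\ge w_i$ by \eqref{contact}, and vanishes at $b$. Its linear part contains some $z_h$ with $h\ge i$. Hence $w_i\le v_h\le v_i\le w_i$. Replace $z_h$ by $x_i$ and reorder.
\end{proof}

\begin{prop}\label{key}
Let $(x_1,\ldots,x_p,y_1,\ldots,y_{n-p})$ be coordinates centred at $b$, where the $x_i$ form a contact sequence of type $w$. Give $x_i$ weight $w_i$, give all $y_j$ one weight $c\ge0$, with $c<w_p$ if $p>0$, and give the $u_i$ any weights. Suppose that $\eta$ has weight $\ge1$, and that the weight one part of $\eta|_{u=y=0}$ is closed.

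{\bf(a)} If $\vartheta$ is a vector-valued $2$-form and $\eta\circ\vartheta$ is closed, then $\vartheta$ has weight $\ge0$.

{\bf(b)} If $c>0$, the weight one part of $\eta|_{u=0}$ is closed.
\end{prop}

\begin{proof}
We reduce both parts to one calculation. Suppose (a) fails. Increase $c$ and the weights of the $u_i$ slightly, so that $c<w_p$ still holds and $\vartheta$ still has a monomial of negative weight. The weight one part $\eta_0$ of $\eta$ is now that of $\eta|_{u=y=0}$, so $d\eta_0=0$. Let $\vartheta_0\ne0$ be the lowest weight part of $\vartheta$. Then $\alpha=\eta_0\circ\vartheta_0$ is closed.

For (b), work on the fibre and assume (a). It applies to $\theta$, as $\eta\circ\theta=d\eta$. Let $\eta_0$ be the weight one part of $\eta$ and $\vartheta_0$ the weight zero part of $\theta$. Then $\alpha=\eta_0\circ\vartheta_0$ equals $d\eta_0$.

In both cases all variables have positive weight, $\vartheta_0$ is homogeneous of weight $\le0$, the form $\alpha$ is closed, and $d\eta_0$ is $0$ or $\alpha$. It suffices to show that $\vartheta_0=0$.

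The components of $\vartheta_0$ along $\partial/\partial y_j$ vanish, since 2-forms have weight $\ge2c>c$. Its component $\vartheta_0^j$ along $\partial/\partial x_j$ is a 2-form of weight at most $w_j$. So it involves neither $x_h$ nor $dx_h$ when $w_h\ge w_j$. Suppose $i$ is minimal with $\vartheta_0^i\ne0$. Then no component of $\vartheta_0$ involves $x_h$ or $dx_h$ with $w_h\ge w_i$.

Taking weight $w_i$ parts in \eqref{contact} gives $x_i=\bar D_1\cdots\bar D_{l-1}(\eta_0(\bar D_l))$, where each $\bar D$ is a constant combination of the $\partial/\partial x_h$ with $w_h\ge w_i$. For such $\bar D$ we have $L_{\bar D}\vartheta_0=0$ and $\iota_{\bar D}\alpha=0$, and so $\iota_{\bar D}d\eta_0=0$. Cartan's formula now gives $L_{\bar D}\alpha=0$ and $L_{\bar D_1}\cdots L_{\bar D_l}\eta_0=dx_i$. Therefore
\[
0=L_{\bar D_1}\cdots L_{\bar D_l}(\eta_0\circ\vartheta_0)=dx_i\circ\vartheta_0=\vartheta_0^i,
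\]
a contradiction.
\end{proof}

\begin{prop}\label{exist}
Suppose $\eta(b)=0$. There are \'etale relative coordinates $(x_i,y_j)$ centred at $b$, with $x_1,\ldots,x_p$ a contact sequence of some type $w$, such that $\eta|_{u=0}$ has weight $\ge1$ for the weights $(w_1,\ldots,w_p,0,\ldots,0)$, and the weight one part of $\eta|_{u=y=0}$ is closed.
\end{prop}

\begin{proof}
We compute weights on the fibre. Suppose we have coordinates, with a contact sequence of length $p$, such that $\eta$ has weight $\ge1$ and closed weight one part when the $y_j$ have weight $w_p$. This holds for $p=0$ with $w_0=\frac12$, since $\eta$ and $d\eta$ vanish at $b$.

Let $c\in[0,w_p]$ be the least weight of the $y_j$ for which $\eta$ has weight $\ge1$. If $c=0$ we are done. Otherwise the weight one part for this weighting is closed: by hypothesis if $c=w_p$, and by Proposition \ref{key}(b) if $c<w_p$. Write it as $dg$ with $g$ homogeneous of weight one.

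As $c$ is minimal, $g$ has a monomial divisible by some $y_j$, say $y_1x^\beta y^{\beta'}$. It has degree at least two, since all weights are at most $\frac12$. Define $x_{p+1}$ by \eqref{contact}, taking for $D_1,\ldots,D_l$ the factors of $\partial_x^\beta\partial_y^{\beta'}$. This extends the contact sequence, with $w_{p+1}=c$. The function $x_{p+1}$ has weight $\ge c$, and $y_1$ occurs in its linear part. So it can replace $y_1$ without changing the weighting. This gives the inductive hypothesis for $p+1$. The process stops at the latest when $p=n$.
\end{proof}

Put $w(b)=(w_1,\ldots,w_p,0,\ldots,0)$. By Lemma \ref{rigid}, this is the least type of a weighting on the fibre at $b$ for which $\eta$ has weight $\ge1$. The lemma also gives $w(b')\ge w(b)$ for all zeros $b'$ of $\eta$ near $b$.

The set of possible values of $w(b)$ contains no infinite strictly increasing sequence. Indeed, a nonzero $w_i$ has the form $(1-\sum_{j<i}\beta_jw_j)/\beta_i$ with $\beta_j\in\N$. Once $w_1,\ldots,w_{i-1}$ are fixed, only finitely many numerators are possible.

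\subsection{Proof of Theorem \ref{resthm}}

First apply (W) to the point $x$, with all weights one. The tensor $\theta$ on $U$ has weight $\ge1$, so its pullback is divisible by $s_1$. We obtain a model on which
\begin{equation}\label{induct}
\pi^*\om=s^N\eta,\qquad\m_x\cO_B=(s^M),\qquad d\eta=s^M\,\eta\circ\vartheta,
\end{equation}
with $\eta,\vartheta$ regular. Note that $\eta\circ\vartheta$ is closed, because $d$ is relative to $s$.

Suppose $\eta$ has zeros. Let $w$ be the least value of $w(b)$, and $\Sigma$ the closed invariant set where it is attained. We construct a new model satisfying \eqref{induct} on which $w(b)>w$ at every zero. After finitely many such rounds $\eta$ has no zeros.
\smallskip

\noindent{\bf Step 1: equations for $\Sigma$.} By a \emph{patch} we mean an open set with \'etale coordinates $(x_i,y_j)$, where the $x_i$ form a contact sequence of type $w$. Finitely many patches cover $\Sigma$. In a patch let $Z=\{x_1=\cdots=x_p=0\}$. Expand $\eta$ along $Z$ in the monomials $x^\beta dx_i$ and $x^\beta dy_j$, giving the $y_j$ weight zero. Finitely many of these have weight less than one. We call their coefficients $g\in\cO_Z$ the \emph{low coefficients}, and write $1-\delta(g)$ for the weight of the monomial of $g$.

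For $b\in Z$ let $I=\{i:s_i(b)=0\}$. For $e\in\R^I_{\ge0}$, let $\ord_e$ be the order at $b$ when $s_i$ has weight $e_i$ and all other variables have weight zero. Put
\[
\mu_b(e)=\min_g\ \ord_e(g)/\delta(g).
\]
For $t>0$ we have $\mu_b(e)\ge t$ exactly when $\eta$ has weight $\ge1$ for the weights $w$ on the $x_i$, the weights $e/t$ on the $s_i$, and zero elsewhere. By Lemma \ref{rigid}, neither this condition nor the resulting weighting depends on the patch.

The function $\mu_b$ is identically $\infty$, or rational and piecewise linear. It depends only on $I$ and on the component of $Z_I=Z\cap\{s_i=0:i\in I\}$ containing $b$. So only finitely many such functions occur.

By Lemma \ref{rigid}, a point $b$ of the patch lies in $\Sigma$ exactly when $b\in Z$ and the low coefficients vanish near $b$ on the fibre of $Z\to\A^r$. Suppose this holds. The $G$-translates of this part of the fibre lie in $\Sigma$, and sweep out an irreducible set of dimension $\dim Z_I$. Within the patch this set lies in $Z_I$. So $\Sigma$ contains $Z_I$ near $b$, and the low coefficients vanish there. Hence, for $b\in Z$,
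\begin{equation}\label{sigma}
b\in\Sigma\quad\Longleftrightarrow\quad\mu_b(1,\ldots,1)>0.
\end{equation}

\noindent{\bf Step 2: a toric modification.} Choose a smooth subdivision of $\R^r_{\ge0}$ on whose cones all the finite functions $\mu_b$ are linear, and apply (T). This preserves \eqref{induct} and the fibres of $s$, and patches pull back to patches. The new functions $\mu_b$ are the restrictions of the old ones to cones.

So we may assume that each $\mu_b$ is $\infty$ or a linear function $\sum\mu_ie_i$. By \eqref{sigma}, near $b$ the set $\Sigma$ is then either $Z$, or the union of the divisors $Z\cap\{s_i=0\}$ with $\mu_i>0$. In particular its irreducible components are smooth.
\smallskip

\noindent{\bf Step 3: removing a component.} Let $C$ be an irreducible component of $\Sigma$. Give $x_j$ weight $w_j$. If $C$ is locally $Z\cap\{s_i=0\}$, also give $s_i$ weight $1/\mu_i$. Give all other variables weight zero. By Step 1 these weightings glue to an invariant filtration along $C$, and $\eta$ has weight $\ge1$. At each point of $C$ we may use the patch of Proposition \ref{exist}. So $\vartheta$ has weight $\ge0$, by Proposition \ref{key}(a).

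Multiply the weights by a common denominator $q$ and apply (W). Then $\eta'=\sigma^{-q}\eta$ and $\vartheta$ are regular on $B'$, and \eqref{induct} persists. If $D$ has level $j$, then $\sigma^{qw_j}D$ is regular on $B'$ and has level $j$. So by \eqref{contact} the $x_j'$ form a contact sequence of type $w$ for $\eta'$, and the preimage of a patch is a patch. Thus $w(b')\ge w$ there, with equality possible only on $Z'=\{x'_1=\cdots=x_p'=0\}$.

If $C$ is locally $Z$, then $Z'$ is empty. Otherwise $s_i=\sigma^{q/\mu_i}s_i'$ with $s_i'$ invertible on $Z'$, and the low coefficients become $\sigma^{-q\delta(g)}g$. So at points $b'\in Z'$ with $\sigma=0$ we have
\[
\mu_{b'}(e)=\mu_i\cdot\frac q{\mu_i}e_\sigma+\sum_{j\ne i}\mu_je_j-qe_\sigma=\sum_{j\ne i}\mu_je_j.
\]
This is again linear, and no component of the new $\Sigma$ lies in $\{\sigma=0\}$. Away from $\sigma=0$ we have $B'\cong(B\setminus C)\times\Gm$. So the number of components of $\Sigma$ has dropped.

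The Galois conjugates of $C$ are disjoint, by the local description in Step 2, and we blow them up together. Repeating Step 3 empties $\Sigma$ and completes the round.
\smallskip

This proves (i) and (ii); we have $N_i>0$ because $E_i$ maps into $X$. For (iii), $\eta|_{B_I}$ is closed by (ii). For $i\in I$ the field $\xi_i$ is tangent to $B_I$, and $L_{\xi_i}\eta=-N_i\eta$. So $f=-\eta(\xi_i)/N_i$ satisfies $df=\eta|_{B_I}$. For $j\in I$ we get $\eta(\xi_j)=\xi_jf=-N_jf$, so $f$ is independent of $i$.\qed

\section{Motivic vanishing cycles of 1-forms}\label{szeta}

\begin{dfn}
Let $\om$ be a 1-form with zero scheme $X$ on a smooth scheme $U$ of dimension $n$. Let $\cL_m\to X$ be the scheme of arcs $\ga(\tau)$ in $U$ modulo $\tau^{m+1}$ with $\ga(0)\in X$. Write $[\tau^m]$ for the coefficient of $\tau^m$. For $m\ge1$ put
\[
F_m(\ga)=[\tau^m]\int_0^\tau\ga^*\om=\frac1m[\tau^m]\,\om(\tau\ga'),\qquad
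Z_m(\om)=\bL^{-nm}[\cL_m,F_m]\in\M_X.
\]
Here $\Gm$ acts by rescaling $\tau$, so that $F_m$ has weight $m$. The same formulae define $Z_m(\om)\in\M_k$ for a formal 1-form over $k[[z_1,\ldots,z_n]]$.
\end{dfn}

By Cartan's formula, the derivative of $F_m$ along a variation $\delta$ of $\ga$ is
\begin{equation}\label{vary}
dF_m(\delta)=[\tau^m]\Bigl(\om(\delta)+\tfrac1m\,d\om(\delta,\tau\ga')\Bigr).
\end{equation}

\begin{thm}\label{zetathm}
Let $\om$ be almost closed.

{\bf(a)} The sequence $Z_m(\om)$ is recurrent. So we may define
\[
MF_{U,\om}=\bL^{-n/2}Z_0(\om)=-\bL^{-n/2}\lim_{T\to\infty}\sum_{m\ge1}Z_m(\om)T^m\in\M_X.
\]
If $B$ is as in Theorem \ref{resthm} for a point $x\in X$, with $k=k(x)$, then
\begin{equation}\label{formula}
MF_{U,\om}(x)=\bL^{-n/2}\Bigl(1-\sum_{I\text{ relevant}}(-1)^{|I|}[B_I,f_I]\Bigr).
\end{equation}

{\bf(b)} $MF_{U,df}=MF_{U,f}^{\rm mot,\phi}$. The motive $MF_{U\times U',\om+\om'}$ is the external product of $MF_{U,\om}$ and $MF_{U',\om'}$. If $\phi:U'\to U$ is smooth of relative dimension $e$, then $MF_{U',\phi^*\om}=\bL^{-e/2}\phi^*MF_{U,\om}$.

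{\bf(c)} $\chi(MF_{U,\om}(x))=\nu_X(x)$ for every closed point $x\in X$.
\end{thm}

\begin{ex}
The forms of Pandharipande and Thomas \cite{PaTh} are defined near $0\in\A^2$. Their leading term is $dP$, for $P$ a general binary form of degree at least $19$, and their zero schemes are fat points which are not critical loci. One blow-up resolves such a form. Equation \eqref{formula} gives the motive $\bL^{-1}([P=0]-[P=1])$.
\end{ex}

\begin{ex}\label{irrat}
The form $\om=y\,dx-zx\,dy$ on $\A^3$ is not almost closed. For arcs based at $(0,0,\lambda)$, the function $mF_m$ is bilinear in the coefficients $x_i,y_j$ with $0<i,j<m$. Its matrix is triangular, with diagonal entries $i-\lambda j$ for $i+j=m$. At most one of these vanishes. By (M3), the fibre of $Z_m(\om)$ is $\bL^{2-m}$ if one vanishes, and $\bL^{1-m}$ otherwise. A recurrence would force $Z_m(\om)=\bL^{1-m}$ for all $m$, outside a fixed finite set of $\lambda$. This fails at every positive rational $\lambda$.
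\end{ex}

\subsection{Proof of Theorem \ref{zetathm}(a),(b)}

Where $\om$ vanishes identically we have $Z_m=1$, and the whole theorem is clear. Otherwise fix $x\in X$, and take $B$ over $k=k(x)$ from Theorem \ref{resthm}. We compute the fibre of $Z_m$ at $x$.

An arc of type $a$ is based at $x$ exactly when the support $I$ of $a$ is relevant. Fix such an $a$, and let $\mathfrak A_a$ be the set of arcs of type $a$. Choose $d$ with $da\in\N^r$, and put $t=\tau^{1/d}$. The pullback $B_a$ of $B$ along $s=t^{da}$ is smooth over $k[[t]]$, with special fibre $B_I$. The group $\Gm$ acts on its sections by
\[
(\lambda\cdot\tilde\ga)(t)=\lambda^{-da}\cdot\tilde\ga(\lambda t).
\]
By (P3), $\pi$ is injective on sections, and identifies the $\mu_d$-fixed sections with $\mathfrak A_a$.

Let $J_h$ be the scheme of $\mu_d$-fixed sections modulo $\tau^{h+1}$. It is a tower of affine bundles over the fixed locus $B_I^{\mu_d}$. The step which adds the coefficient of $t^j$ is a torsor under $(t^jTB_I)^{\mu_d}$. Each eigenspace of $TB_I$ occurs for $h+1$ values of $j\ge0$, so $\dim J_h=n(h+1)$.

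Along a fixed section, the invariant tangent vectors form a free $k[[\tau]]$-module with a basis $t^{j_i}\zeta_i$, where the $\zeta_i$ are a basis of all tangent vectors and $0\le j_i<d$. By (P2), the image of this module under $d\pi$ has colength $\pr a\ell+\alpha_Y$, where $\alpha_Y=\sum j_i/d$. This number $\alpha_Y$ depends only on $a$ modulo $\Z^r$ and on the component $Y$ of $B_I^{\mu_d}$.

Now apply the change of variables lemma \cite[Lem.~3.4]{DL1}, \cite[Lem.~9.2]{Looi} to $B_a\to U_{k[[t]]}$. This morphism is injective on sections and has Jacobian of constant finite order. The lemma says that the image on sections is a cylinder, and that on jets of high order the map is a piecewise affine bundle over its image, modelled on the kernel of $d\pi$. This affine structure is intrinsic, hence equivariant. A finite group acting on an affine space has a fixed point, so we can pass to $\mu_d$-fixed loci.

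We find that for $h\gg0$ the set $\mathfrak A_a$ is the preimage of a constructible set $\mathfrak A_{a,h}\subseteq\cL_h$. Moreover $J_h\to\mathfrak A_{a,h}$ is an equivariant piecewise affine bundle, of rank $\pr a\ell+\alpha_Y$ on the part over $Y$. Put $c_Y=n-\dim Y-\alpha_Y$, and
\[
V_a=\sum_Y\bL^{c_Y-\pr a\ell}[Y],\qquad W_a=\sum_Y\bL^{c_Y-\pr a\ell}[Y,f_I].
\]
Then $\bL^{-nh}[\mathfrak A_{a,h}]=V_a$.

Next we compute $F_m$ on $\mathfrak A_a$. The vector $v=\tau\partial_\tau\tilde\ga-\sum a_i\xi_i$ is tangent to the fibres of $s$, and $d\pi(v)=\tau\ga'$. So Theorem \ref{resthm}(iii) gives
\[
\om(\tau\ga')=\tau^{\pr aN}\eta(v),\qquad \eta(v)|_{t=0}=\pr aN\,f_I(\tilde\ga(0)).
\]
There are three cases.
\begin{itemize}
\item If $\pr aN>m$, then $F_m=0$. This also holds for arcs contained in $X$.
\item If $\pr aN=m$, then $F_m=f_I(\tilde\ga(0))$. So $\mathfrak A_a$ contributes $W_a$ to $Z_m$.
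\item If $\pr aN<m$, put $j=d(m-\pr aN)$. Then $F_m$ depends only on $\tilde\ga$ modulo $t^{j+1}$. By \eqref{vary} and Theorem \ref{resthm}(ii), its derivative in the direction $t^j\zeta$ is $\eta(\zeta)$, evaluated at $\tilde\ga(0)$. The linear form $t^{-j}\eta=\tau^{-m}\pi^*\om$ on $t^jTB_I$ is nonzero and $\mu_d$-invariant, so it is nonzero on the invariant vectors. By (M3), $\mathfrak A_a$ contributes zero.
\end{itemize}

The stabilizers of $G$ have bounded order, so the types which occur have bounded denominators. Only finitely many satisfy $\pr aN\le m$, and we obtain
\[
Z_m(x)=1-\sum_{\pr aN\le m}V_a+\sum_{\pr aN=m}W_a.
\]
Therefore
\begin{equation}\label{series}
\sum_{m\ge1}Z_m(x)T^m=\frac{T-\sum_aV_aT^{\lceil\pr aN\rceil}}{1-T}+\sum_{\pr aN\in\Z}W_aT^{\pr aN}.
\end{equation}

The types fall into finitely many sets $a_0+\N^I$ with $a_0\in(0,1]^I$. Adding $b\in\N^I$ to $a_0$ multiplies $V_{a_0}$ and $W_{a_0}$ by $\bL^{-\pr b\ell}$; for $W_{a_0}$ this uses (M4). So each sum on the right of \eqref{series} is a finite combination of the series
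\[
\frac{T^{\lceil\pr{a_0}N\rceil}}{\prod_{i\in I}(1-\bL^{-\ell_i}T^{N_i})},
\]
which have degree $\le0$. Thus the fraction in \eqref{series} tends to $-1$. In the last sum, the degree is zero only for $a_0=(1,\ldots,1)$. In that case $W_{a_0}=\bL^{-\pr{a_0}\ell}[B_I,f_I]$, and the limit is $(-1)^{|I|}[B_I,f_I]$. This proves \eqref{formula}.

The model $B$, with its finitely many blow-ups and the properties in Theorem \ref{resthm}, spreads out over a dense open subset $S$ of the closure of $x$. So do the $V_{a_0}$ and $W_{a_0}$. The computation applies at every point of $S$ with the same numerical data. By (M1), \eqref{series} holds over $S$. Noetherian induction now proves (a).

For (b), let $\om=df$. We may assume that $f$ vanishes on $X^\red$, so that $F_m=[\tau^m]f(\ga)$. Consider the arcs with $\ord f(\ga)=j<m$. On them the time $u$ flow of $\tau^{m-j+1}\partial_\tau$ adds $ujF_j$ to $F_m$, and $F_j\ne0$. So they contribute zero, by (M3). Hence over $X$
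\[
\sum_{m\ge1}Z_m(df)T^m=\frac{T-Z_f^{\rm naive}(T)}{1-T}-Z_f(T).
\]
Here $Z_f^{\rm naive}$ and $Z_f$ are the zeta functions of \cite[\S3]{DL3}, which count arcs with $\ord f(\ga)=m$ and with $f(\ga)\equiv\tau^m$ respectively. Both are rational of degree $\le0$. So $Z_0(df)=1-MF^{\rm mot}_{U,f}$, where $MF^{\rm mot}_{U,f}=-\lim Z_f$. This agrees with the definition of $MF^{\rm mot,\phi}_{U,f}$ in \cite[\S2.3]{BJM}.

Finally, $Z_m(\om+\om')$ is the external product of $Z_m(\om)$ and $Z_m(\om')$ by (M2), and $Z_m(\phi^*\om)=\phi^*Z_m(\om)$ by (M3). Now use \S\ref{srec}.\qed

\subsection{Proof of Theorem \ref{zetathm}(c)}

By the Lefschetz principle we may take $\K=\C$. The torus $\Gm^I$ acts on $B_I$ with finite stabilizers, and $f_I$ is semi-invariant. So $\chi(f_I^{-1}(0))=0$, and $\chi(f_I^{-1}(1))=0$ if $|I|\ge2$. Write $\chi_i=\chi(f_{\{i\}}^{-1}(1))$. By \eqref{formula} we must prove that
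\begin{equation}\label{acampo}
\nu_X(x)=(-1)^n\Bigl(1-\sum_{M_i>0}\chi_i\Bigr).
\end{equation}

Relative 1-forms on $B$ descend to the bundle $\Omega=\Omega^1_V(\log\sum E_i)$ on the orbifold $V$. The residue along $E_i$ corresponds to contraction with $-\xi_i$. The form $\eta$ spans a line subbundle $\Lambda\subseteq\Omega$, and $\pi^*\om$ is a section of $\Lambda$ with divisor $\sum N_iE_i$.

Take $\rho$ as in Theorem \ref{behrend}, and let $V_\epsilon=\pi^{-1}\{\rho\le\epsilon^2\}$. As $\m_x\cO_B=(s^M)$, the form $\beta=\partial\log\rho$ extends to a $C^\infty$ section of $\Omega$ over $V_\epsilon$, with residue $M_i$ along $E_i$. The compact set $\pi^{-1}(x)$ is the union of the $E_i$ with $M_i>0$. So $\beta$ has no zeros in $V_\epsilon$, for small $\epsilon$.

Suppose $M_j=0$. A point of $E_j\cap\pi^{-1}(x)$ also lies on some $E_i$ with $M_i>0$. There the residues of $\beta$ along $E_i,E_j$ are $(M_i,0)$. Those of $\eta$ are proportional to $(N_i,N_j)$, by Theorem \ref{resthm}(iii). Hence, for small $\epsilon$,
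\begin{equation}\label{avoid}
\beta\notin\Lambda\quad\text{at every point of }E_j\cap V_\epsilon.
\end{equation}

We count the zeros of $\lambda\pi^*\om-\beta$ in $V_\epsilon$ with multiplicities, for $\lambda\gg0$, in two ways. There are none over $X$, where $\pi^*\om$ vanishes. So we may count the zeros of $\lambda\om-\partial\rho/\rho$ in the punctured ball in $U$. This map has degree $\nu_X(x)$ on the sphere of radius $\epsilon$, by Theorem \ref{behrend}(iii). On a very small sphere it has the degree of $z\mapsto-\bar z$, which is $(-1)^n$. So the count is $\nu_X(x)-(-1)^n$.

On the other hand, the graphs of $\lambda\pi^*\om$ converge as cycles in $\Omega$ to $\sum N_i[\Lambda|_{E_i}]$. By \eqref{avoid}, this cycle meets the graph of $\beta$ only in its components with $M_i>0$. These lie over compact divisors, away from the boundary of $V_\epsilon$. Conservation of intersection numbers gives
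\begin{equation}\label{count}
\nu_X(x)-(-1)^n=\sum_{M_i>0}N_i\int_{E_i}c_{n-1}(\Omega/\Lambda).
\end{equation}

Fix $i$ with $M_i>0$, and let $D=\sum_{j\ne i}E_j\cap E_i$. The residue along $E_i$ restricts to a section of $\Lambda^{-1}|_{E_i}$. Its zero locus $H$ is given on each $B_I$ by $f_I=0$. As $df_I=\eta$ vanishes nowhere, $H$ is smooth and transverse to the strata of $D$. The residue sequences give
\[
c(\Omega/\Lambda)|_{E_i}=c\bigl(\Omega^1_{E_i}(\log D)\bigr)(1-[H])^{-1}=c\bigl(\Omega^1_{E_i}(\log(D+H))\bigr).
\]
By the Gauss--Bonnet theorem for stacks \cite[Prop.~1.6]{Behr}, applied to $E_i$ and the closed strata of $D+H$, the integral in \eqref{count} is $(-1)^{n-1}$ times the orbifold Euler characteristic of
\[
E_i\setminus(D\cup H)=[f_{\{i\}}^{-1}(1)/\mu_{N_i}].
\]
This Euler characteristic is $\chi_i/N_i$, and \eqref{acampo} follows.\qed

\section{Dependence of $MF_{U,\om}$ on $\om$}\label{sdep}

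The next two results play the roles of \cite[\S3]{BJM} and \cite[\S4]{BJM} in our gluing argument. They must be proved over non-closed fields $k$, since a motive is not determined by its fibres at closed points.

\begin{prop}\label{gauge}
Let $\om,\om'$ be almost closed formal $1$-forms over $k[[z_1,\ldots,z_n]]$. Suppose $\om'=\om\circ A$ for a matrix $A$ of power series, and all eigenvalues of $A(0)$ lie in $\K\setminus\{0\}$. Then $Z_m(\om)=Z_m(\om')$ in $\M_k$ for all $m\ge1$.
\end{prop}

\begin{proof}
We may take $A(0)$ upper triangular. Put $A_t=1+t(A-1)$ and $\om_t=\om\circ A_t$, and work with coefficients in $k[t,\det A_t(0)^{-1}]$. The form $\om_t=(1-t)\om+t\om'$ has the same ideal as $\om$ and $\om'$. So $d\om_t=\om_t\circ\theta_t$ for some $\theta_t$. Also $\partial_t\om_t=\om_t\circ C_t$, with $C_t=A_t^{-1}(A-1)$.

Write arcs as $\ga=\sum_{j=1}^m\ga_j\tau^j$, and let $F_{m,t}$ be the function $F_m$ of $\om_t$. As $\tau\ga'$ is divisible by $\tau$, the equation
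\[
\delta+\tfrac1m\theta_t(\delta,\tau\ga')=-\tfrac1mC_t(\tau\ga')\pmod{\tau^{m+1}}
\]
has a unique solution $\delta=\sum_{j=1}^m\delta_j\tau^j$. By \eqref{vary} we have $dF_{m,t}(\delta)+\partial_tF_{m,t}=0$. Moreover
\[
\delta_j=-\tfrac jm\,C_t(0)\ga_j+(\text{a polynomial of weight $j$ in }\ga_1,\ldots,\ga_{j-1}).
\]

Choose a finitely generated field $k_0\subseteq k$ containing the finitely many coefficients involved, and all $m$-th roots of the eigenvalues of $A(0)$. Embed $k_0$ in $\C$. Integrate $\dot\ga=\delta$ along a path from $t=0$ to $t=1$ avoiding the zeros of $\det A_t(0)$. This amounts to solving $m$ linear differential equations in turn. We get a $\Gm$-equivariant polynomial automorphism $\Psi$ of $\C^{nm}$ with $F_{m,1}\circ\Psi=F_{m,0}$. Its $j$-th component is $A(0)^{-j/m}\ga_j$ plus a polynomial in $\ga_1,\ldots,\ga_{j-1}$, for some upper triangular branch of $A(0)^{-j/m}$.

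Thus $\Psi\in g\,\mathcal U(\C)$, where $g$ is diagonal with entries in $k_0$, and $\mathcal U$ is the unipotent group of equivariant automorphisms with unitriangular linear part. The $k_0$-scheme $\{\Psi\in g\,\mathcal U:F_{m,1}\circ\Psi=F_{m,0}\}$ is therefore nonempty. It is a torsor under the stabilizer of $F_{m,0}$ in $\mathcal U$. Torsors under unipotent groups are trivial in characteristic zero. So there is such a $\Psi$ over $k$.
\end{proof}

Let $\om$ be almost closed on $U$, and $x\in X$. The Hessian induces a nondegenerate quadratic form $q_x$ on $T_xU/T_xX$, of rank $r$ say. Put $\Theta(q_x)=\bL^{-r/2}[\A^r,q_x]$. Stratifying $X$ by rank gives a motive $\Theta_{U,\om}\in\M_X$ with these fibres.

As $\sqrt{-1}\in\K$, the form $q_x\oplus q_x$ is hyperbolic, and a hyperbolic plane has class $\bL$ by (M3). So $\Theta_{U,\om}^2=1$. At closed points $\Theta(q_x)=1$.

\begin{prop}\label{split}
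Let $k=k(x)$. There is a smooth formal subscheme of $U_k$ at $x$, containing the germ of $X_k$ and of dimension $n-r=\dim T_xX$, to which $\om$ restricts as an almost closed form $\om^{\min}$ cutting out $X_k$. The sequence $Z_m(\om^{\min})$ is recurrent, and
\[
MF_{U,\om}(x)\odot\Theta(q_x)=\bL^{-(n-r)/2}Z_0(\om^{\min}).
\]
\end{prop}

\begin{proof}
Choose coordinates $(z,y)$ at $x$ such that $T_xX=\{dy=0\}$. Write $\om=\sum a_idz_i+\sum b_jdy_j$. As the Hessian is symmetric, $a\equiv0$ and $b\equiv q_xy$ modulo $\m^2$. So $\{b=0\}$ is a smooth graph $y=h(z)$, with $h\in\m^2$. Replacing $y$ by $y-h(z)$, we may assume that $(b)=(y)$.

The form $\om^{\min}=\om|_{y=0}$ cuts out $X_k$ and is almost closed. The difference between $\om$ and $\om^{\min}+\frac12dq_x(y)$ has coefficients in $(y)\cap\m^2=\m\cdot(y)$. So Proposition \ref{gauge} applies with $A(0)=1$, and $Z_m(\om)(x)=Z_m(\om^{\min})Z_m(\frac12dq_x)$.

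For $\frac12dq_x$, the function $F_m$ is independent of $y_m$, and pairs $y_j$ hyperbolically with $y_{m-j}$ for $0<j<m/2$. If $m$ is even there is one further term $\frac12q_x(y_{m/2})$. Hence $Z_m(\frac12dq_x)=(\bL^{r/2}\Theta(q_x))^{1-m}$, and
\[
Z_m(\om^{\min})=Z_m(\om)(x)\odot\bigl(\bL^{r/2}\Theta(q_x)\bigr)^{m-1}.
\]
Both factors are recurrent. Now put $m=0$.
\end{proof}

\section{Motives on schemes with symmetric obstruction theories}\label{smain}

\subsection{Symmetric structures}

For $x\in X$ let $\Rel_xX=H^{-1}(L_X\otimes^Lk(x))$, where $L_X$ is the cotangent complex. For any embedding in a smooth scheme $U$, this is the kernel of $I_X\otimes k(x)\to T_x^*U$. Suppose $X$ is the zero scheme of an almost closed form $\om$ on $U$. The surjection $\om:T_xU\to I_X\otimes k(x)$ then restricts to a surjection
\begin{equation}\label{kappa}
\ka_x:T_xX\longrightarrow\Rel_xX,
\end{equation}
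since the Hessian has kernel $T_xX$.

\begin{dfn}
A \emph{symmetric structure} on a scheme $X$ is a family of linear maps $\ka_x:T_xX\to\Rel_xX$, one for each $x\in X$, such that $X$ is covered by charts. Here a \emph{chart} $(R,U,\om)$ identifies an open set $R\subseteq X$ with the zero scheme of an almost closed form $\om$ on $U$, inducing the given maps by \eqref{kappa}.

In a chart, $\det q_x$ defines an isomorphism $\varepsilon_x:K_U^{\otimes2}|_x\to(\det T_x^*X)^{\otimes2}$. An \emph{orientation} consists of a line bundle $L$ on $X^\red$, and a covering family of charts equipped with isomorphisms $\iota:L^{\otimes2}\to K_U^{\otimes2}$ over $R^\red$. We require that for every $x$ the map $\varepsilon_x\circ\iota_x$ is independent of the chart in the family, up to a factor in $\K\setminus\{0\}$. For such an \emph{oriented chart}, $Q_{R,U,\om}\to R$ denotes the principal $\Z_2$-bundle of square roots of $\iota$.
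\end{dfn}

Products of schemes with symmetric structures have symmetric structures. A smooth morphism $\phi:Y\to X$ pulls $\ka$ back to $\phi^*\ka=\ka\circ d\phi$, because $\phi$ extends locally to a smooth morphism of ambient spaces.

\begin{ex}\label{exsot}
A symmetric obstruction theory $\mathcal E\to L_X$ defines maps $T_xX\cong H^{-1}(\mathcal E|_x)\to\Rel_xX$. They form a symmetric structure, by Theorem \ref{behrend}(i). In each chart given by that theorem, $\det\mathcal E\cong K_U^{\otimes2}$. Under this isomorphism $\varepsilon_x$ becomes, up to sign, the intrinsic isomorphism $\det\mathcal E|_x\cong\det H^0(\mathcal E|_x)\otimes\det H^{-1}(\mathcal E|_x)^*$. So a square root of $\det\mathcal E|_{X^\red}$ gives an orientation.
\end{ex}

\begin{ex}\label{exdcrit}
On a d-critical locus $(X,s)$, any two critical charts embed locally in a third \cite[Th.~5.3]{BJM}. So the forms $df$ define a symmetric structure. The transition maps of the canonical bundle $K_{X,s}$ are given by determinants of normal Hessians \cite[Def.~4.2, Th.~5.4]{BJM}, and so respect the $\varepsilon_x$ up to constants. Thus a square root of $K_{X,s}$ gives an orientation, and the bundles $Q_{R,U,df}$ are those of \cite[Th.~5.10]{BJM}.
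\end{ex}

\subsection{The main result, and applications}

\begin{thm}\label{mainthm}
Let $X$ be a scheme with a symmetric structure $\ka$.

{\bf(a)} There is a unique $MF_{X,\ka}\in\M_X$ such that, for every chart,
\[
MF_{X,\ka}|_R=MF_{U,\om}\odot\Theta_{U,\om}\quad\text{in }\M_R.
\]
Its fibrewise Euler characteristic is $\nu_X$. It is multiplicative for products, and $MF_{Y,\phi^*\ka}=\bL^{-e/2}\phi^*MF_{X,\ka}$ for $\phi:Y\to X$ smooth of relative dimension $e$.

{\bf(b)} An orientation $L$ determines a motive $MF_{X,\ka,L}\in\M_X$ with the same fibres at closed points. Its image in $\oM_X$ is the unique element such that, for every oriented chart,
\[
MF_{X,\ka,L}|_R=MF_{U,\om}\odot\Upsilon(Q_{R,U,\om})\quad\text{in }\oM_R.
\]
For an oriented d-critical locus, this image is the motive $MF_{X,s}$ of \cite{BJM}.

{\bf(c)} The fibre of $MF_{X,\ka}$ at a closed point $x$ depends only on $\hat\cO_{X,x}$. If $X$ is proper, the whole motive $MF_{X,\ka}\in\M_X$ is independent of $\ka$.
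\end{thm}

Example \ref{exsot} and Theorem \ref{behrend}(ii) give:

\begin{cor}
Let $X$ be a projective $\C$-scheme admitting a symmetric obstruction theory. The pushforward of $MF_{X,\ka}$ to a point is a motive $[X]_{\rm mot}\in\M_\C$ depending only on the scheme $X$, and $\chi([X]_{\rm mot})=\deg[X]^{\rm vir}$. It is multiplicative for products, and equals $\bL^{-\dim X/2}[X]$ for $X$ smooth and connected.
\end{cor}

\begin{ex}\label{nonproper}
Take $U=\A^1\times\Gm$ with coordinates $(z,y)$. The forms $d(z^3)$ and $d(yz^3)$ have the same zero scheme $\{z^2=0\}$, and $\Theta=1$ for both. Their motives are $\bL^{-1}(1-[z^3=1])$ and $\bL^{-1}(1-[yz^3=1])$. The pushforwards to a point are $\bL^{-1}(\bL-1)(1-[\mu_3])\ne0$ and $0$. So properness is needed in (c).
\end{ex}

\subsection{Proof of Theorem \ref{mainthm}}

{\bf(a)} By (M1) we need only compare two charts at a point $x$ of their overlap. Take the two minimal forms of Proposition \ref{split}. The identity of the completed local ring of $X_{k(x)}$ lifts to an isomorphism between the two minimal ambient spaces. So we may regard both as forms over $k(x)[[z]]$, with one ideal $I_X\subseteq\m^2$.

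Now $\Rel_xX=I_X/\m I_X$, and both forms induce $\ka_x$. So they agree modulo $\m I_X$, and differ by a matrix $A$ with $A(0)=1$. By Propositions \ref{gauge} and \ref{split}, the two motives have the same fibre at $x$. The remaining claims follow from Theorem \ref{zetathm}(b),(c). Indeed $\Theta$ is multiplicative, commutes with smooth pullback, and is $1$ at closed points.
\smallskip

\noindent{\bf(b)} Take an oriented chart, and write $Q=Q_{R,U,\om}$. Stratify $R^\red$ so that on each stratum $q_x$ is diagonalized with constant rank. Let $P$ be the $\Z_2$-bundle of square roots of $\det q_x$ on a stratum. Then $P\otimes Q$ parametrizes square roots of $\varepsilon_x\circ\iota_x$. So its fibres are independent of the oriented chart, up to isomorphism. By (M1), the motives $\Upsilon(P\otimes Q)$ glue to some $\Upsilon_L\in\M_X$. Put
\[
MF_{X,\ka,L}=MF_{X,\ka}\odot\Upsilon_L.
\]
On a stratum, $\Theta_{U,\om}=\prod\Upsilon(P_i)$ by (M2), where $P_i$ is the bundle of square roots of the $i$-th diagonal entry. In the quotient ring this gives $\Theta_{U,\om}=\Upsilon(P)$, and hence $\Theta_{U,\om}\Upsilon_L=\Upsilon(Q)$. This proves the formula. Uniqueness holds as the oriented charts cover $X$. The last claim follows from Theorem \ref{zetathm}(b) and Example \ref{exdcrit}.
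\smallskip

\noindent{\bf(c)} We use a form of the pole placement lemma from linear control theory.

\begin{lem}\label{poles}
Let $\ka,\ka':W\to W'$ be surjections of finite-dimensional $k$-vector spaces. Suppose $\ka'-t\ka$ is surjective for all $t\in\bar k\setminus\K$. Then $\ka'=\ka A_0$ for an automorphism $A_0$ of $W$ whose eigenvalues lie in $\K$.
\end{lem}

\begin{proof}
If $\dim W=\dim W'$, take $A_0=\ka^{-1}\ka'$. Otherwise there is $v\ne0$ with $\ka v=\ka'v$. By induction there is a solution for the induced maps $W/\langle v\rangle\to W'/\langle\ka v\rangle$. Lift it to $W$ with $A_0v=v$. Then $\ka'-\ka A_0$ kills $v$ and takes values in $\langle\ka v\rangle$. We remove this error by adding to $A_0$ a linear map $W/\langle v\rangle\to\langle v\rangle$.
\end{proof}

Suppose two minimal formal forms have the same ideal, and their maps \eqref{kappa} satisfy the hypothesis of the lemma. Then they differ by a matrix $A$ with $A(0)=A_0$, and Proposition \ref{gauge} applies. At a closed point $k=\K$, so the hypothesis is automatic. This proves the first claim.

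Now let $X$ be proper, with symmetric structures $\ka,\ka'$. Consider the constructible set
\[
\Xi=\bigl\{(x,[t:t'])\in X\times\mathbb P^1: t'\ka'_x-t\ka_x\text{ is not surjective}\bigr\}.
\]
We claim that it is closed. Let $x$ be a closed point. The restriction to $\{b=0\}$ in the proof of Proposition \ref{split} can be done with algebraic coordinates. This gives charts $U,U'$ near $x$ for $\ka,\ka'$, both of dimension $\dim T_xX$. Choose a smooth subvariety of $U\times U'$ of this dimension containing the diagonal copy of $X$ near $x$. It is \'etale over both factors at $x$. After shrinking it, we obtain forms $\om,\om'$ on a single ambient space, minimal at $x$, inducing $\ka,\ka'$.

If $t'\ka_x'-t\ka_x$ is surjective, then $t'\om'-t\om$ generates $I_X$ at $x$, by Nakayama's lemma. The same then holds at all nearby points and parameters. There $t'\om'-t\om$ is an almost closed form cutting out $X$, so its maps \eqref{kappa} are surjective. This proves the claim.

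As $X$ is proper, the image of $\Xi$ in $\mathbb P^1$ is closed. It misses $0$ and $\infty$, so it is a finite set of $\K$-points. Hence Lemma \ref{poles} applies to $\ka_x,\ka'_x$ at every $x\in X$, closed or not. Propositions \ref{gauge} and \ref{split} and (M1) give $MF_{X,\ka}=MF_{X,\ka'}$.\qed

\subsection{Extension to stacks}

Let $\mathcal X$ be an Artin stack of finite type, in the sense of \cite{LMB}. A \emph{symmetric structure} on $\mathcal X$ assigns a symmetric structure $\ka_Y$ to each scheme $Y$ smooth over $\mathcal X$, compatibly with smooth pullback. A d-critical stack has one, by Example \ref{exdcrit}.

So does a Deligne--Mumford stack with a symmetric obstruction theory. To see this, define $\ka_Y$ by pulling back the maps of Example \ref{exsot}. Embed $Y$ locally in a smooth $U$, minimally at a closed point $y$. The kernel $\mathcal A$ of the linear map $d:I_Y\Omega^1_U\to\Omega^2_U|_Y$ is a coherent sheaf. Stratify $Y$ so that the spaces $T_xY$ and $\Rel_xY$ form vector bundles on the strata. Let $\mathcal H$ be the sum of the direct images of the bundles of maps between them.

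Then \eqref{kappa} defines a map of quasi-coherent sheaves $\mathcal A\to\mathcal H$, compatible with \'etale base change. Pulling back charts on $\mathcal X$ shows that $\ka_Y$ lies \'etale locally in its image. So it does Zariski locally. A preimage generates $I_Y$ near $y$, by Nakayama's lemma, and gives a chart.

\begin{cor}
Let $\mathcal X$ have a symmetric structure. There is a unique way to assign a motive $MF_\phi\in\M_S$ to each morphism $\phi:S\to\mathcal X$ from a scheme, compatibly with pullback, such that $MF_\phi=\bL^{e/2}MF_{S,\ka_S}$ when $\phi$ is smooth of relative dimension $e$.
\end{cor}

\begin{proof}
Every field-valued point of an Artin stack lifts to a scheme smooth over it \cite[Th.~6.3]{LMB}. So $S$ has a stratification whose strata lift to schemes smooth over $\mathcal X$, and this determines $MF_\phi$. Two lifts of a point give a point of the fibre product, which again lifts to a scheme smooth over that product. By the pullback formula in Theorem \ref{mainthm}(a), both lifts give the same fibre. Now use (M1).
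\end{proof}

\end{document}
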